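# Left orders and taut foliations for tunnel number one knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lyu proved that the meridian of a non-simple (1,1)-knot is detected by a co-oriented taut foliation. We show that on any knot manifold of tunnel number one, every rational slope arising from a left order is detected by such a foliation. Hence every meridional slope of every tunnel number one knot in $S^3$ is detected, as Boyer, Gordon and Hu conjectured. For hyperbolic L-space knots of tunnel number one, we determine all detected slopes and prove the L-space conjecture for every surgery.

## 1. Introduction

A *knot manifold* is a compact, connected, orientable, irreducible 3-manifold $M$ whose boundary is an incompressible torus. It has *tunnel number one* if it contains a properly embedded arc whose exterior is a handlebody. Write $G=\pi_1M$ and $P=\pi_1\partial M$.

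A rational slope is *CTF-detected* if some co-oriented taut foliation of $M$ meets $\partial M$ transversely in a foliation that has no Reeb annulus and has a closed leaf of that slope [BGH1]. Foliations are $C^0$; their leaves can be smoothed [Ca2].

Given a left order on $G$, a unique line in $P\otimes\mathbb R$ has only positive elements of $P$ on one side and only negative elements on the other. We call it the *slope of the order*. The trivial group does not count as left-orderable.

### Previous results

Boyer, Gordon and Hu conjectured that if the longitude $\lambda$ of $M$ is integrally null-homologous, then every slope at distance one from $\lambda$ is CTF-detected [BGH1, Conjecture 1.6]. The following results are known.

- The conjecture holds when $M$ fibres [BGH1].
- The meridian of a non-simple (1,1)-knot in $S^3$ or a lens space is CTF-detected [Ly1].
- For (1,1) non-L-space knots, every other rational slope is realized by a taut foliation meeting the boundary in circles [Ly2].
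- Surgeries of slope less than $2g-1$ on nontrivial positive braid knots of genus $g$ have co-oriented taut foliations [Nie]. This includes the (1,1) L-space knots in $S^3$.
- A closed, orientable, irreducible 3-manifold of Heegaard genus two with left-orderable group has a co-oriented taut foliation [Li].

The last theorem does not apply to the meridian of a knot in $S^3$, since that filling has trivial group.

### New results

**Theorem 1.** *Let $M$ be a knot manifold of tunnel number one. If a left order on $\pi_1M$ has rational slope $r$, then $r$ is CTF-detected.*

**Corollary 2.** *Let $M$ be a knot manifold of tunnel number one with $H_1(M)\cong\mathbb Z$ and Seifert genus $g$. Every slope whose distance from $\lambda$ divides $2g-1$ is CTF-detected. In particular:*

1. *For every nontrivial tunnel number one knot in $S^3$, the meridian, all slopes $1/n$, and the slopes $\pm(2g-1)$ are CTF-detected.*
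2. *An irreducible integer homology sphere containing such an $M$, with $\partial M$ incompressible, has a co-oriented taut foliation.*

Nontrivial (1,1)-knots in $S^3$ have tunnel number one, while tunnel number one knots can have arbitrarily large bridge number with respect to a Heegaard torus [MMS]. Thus Corollary 2 extends the theorem of [Ly1] in $S^3$ to a much larger class of knots and to infinitely many slopes, with no fibring assumption.

For L-space knots, by which we mean knots with a positive L-space surgery, we obtain a complete answer.

**Theorem 3.** *Let $K\subset S^3$ be a hyperbolic L-space knot of tunnel number one and genus $g$.*

1. *The CTF-detected slopes are exactly the meridian and the rational numbers $r\le 2g-1$.*
2. *For $r\in\mathbb Q$ the following are equivalent: $r<2g-1$; $S^3_r(K)$ is not an L-space; $\pi_1S^3_r(K)$ is left-orderable; $S^3_r(K)$ has a co-oriented taut foliation.*

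The proof uses a construction of left orders that needs no assumption on tunnel number. The *degeneracy locus* of a hyperbolic fibred knot is the multicurve $\delta=N\mu+k\lambda$ swept out on $\partial M$ by the $N$ stable prongs of the monodromy at the puncture.

**Theorem 4.** *Let $K\subset S^3$ be a hyperbolic fibred knot of genus $g$ with degeneracy locus $N\mu+k\lambda$. Put $u=4g-2-N$, and let $v\equiv k \pmod 2$ be an integer with $Nv+ku\neq0$. If*
$$|pv+qu|<|qN-pk|,$$
*then $\pi_1S^3_{p/q}(K)$ is left-orderable.*

For left-orderable fillings when the invariant foliations are co-orientable, see [Zu, Zh].

**Scope.** We do not prove the Boyer–Gordon–Hu conjecture in general. Theorem 1 also applies to knots in lens spaces, but we do not construct the orders needed to recover the lens space case of [Ly1].

**Sources of ideas.** Using the lowest part of a genus two Heegaard diagram is an idea of S. Rasmussen and Li [Li]. For a knot manifold, a theorem of Weinbaum makes the lowest corner unique, which allows a short proof. Building foliations from oriented triangulations follows [Ca1, Du]. Theorem 4 develops the flipping construction of [CD] and the recalibration of [BGH2]. Its new feature is that the local orders need not be lifts of circular orders.

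## 2. Foliations from heights

We allow triangulations in which faces of the same simplex are identified. Let $M$ be triangulated, and let $G$ act on $\mathbb R$ by increasing homeomorphisms. Let $f$ be an injective equivariant map from the vertices of $\widetilde M$ to $\mathbb R$, called the *height*. Orient every edge upward.

The *ascending link* of a vertex is the subcomplex of its link spanned by the outgoing edges. The *descending link* is spanned by the incoming edges. Call an interior vertex *regular* if its descending link is contractible. Call a boundary vertex *regular* if its ascending link is contractible and meets the boundary circle of the link in one arc, possibly a point.

**Lemma 5.** *Suppose every vertex is regular. Then $f$ extends to an equivariant function on $\widetilde M$, strictly increasing along edges, whose level sets define a co-oriented foliation of $M$ transverse to $\partial M$. Every leaf meets the 1-skeleton, and every boundary leaf meets the 1-skeleton of $\partial M$.*

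*Proof.* Choose a representative $a_0$ of each orbit of vertices. For $a=\gamma a_0$ put $c_a(t)=f(a_0)-\gamma^{-1}t$. This is a decreasing homeomorphism of $\mathbb R$ vanishing at $f(a)$, and $c_{\gamma a}(\gamma t)=c_a(t)$ for all $\gamma$.

If $z$ has barycentric coordinates $z_a$, define $f(z)$ as the unique solution $t$ of
$$\sum_a z_a\,c_a(t)=0. \tag{1}$$
This extension is continuous and equivariant. Each level set meets each simplex in a hyperplane section, which gives the assertions about 1-skeleta. It remains to show that $f$ is locally a coordinate function.

Let $z$ lie in the interior of a simplex of positive dimension, with lowest vertex $a$ and highest vertex $b$. For $t$ near $f(z)$ we have $c_a(t)<0<c_b(t)$. So near $z$, transferring barycentric weight from $a$ to $b$ strictly increases $f$. These segments fibre a neighbourhood of $z$ over a disc, or over a half-disc if $z$ is on the boundary. The projection and $f$ together give a chart.

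Near a vertex $a$, use the coordinates
$$y_b=\frac{z_b}{z_a}\,|c_b(f(z))|$$
on the cone over the link, where $b$ runs over the vertices of the link. Put $\ell(y)=\sum_b\varepsilon_by_b$, where $\varepsilon_b$ is the sign of $f(b)-f(a)$. Equation (1) becomes $-c_a(f(z))=\ell(y)$. This recovers $f(z)$, and then $z$, continuously from $y$. Thus $f$ is locally equivalent to $\ell$.

In the link, $\{\ell=0\}$ is the frontier of a regular neighbourhood of the ascending link, and also of the descending link. By regularity it is a single circle, or a single proper arc at a boundary vertex. The set $\{|\ell|\le\frac12\}$ is a product collar of it, with a disc on each side. Coning this picture identifies $\ell$ with a linear coordinate on $\mathbb R^3$, or with one on a half-space whose levels are transverse to the boundary. ∎

## 3. Proof of Theorem 1

We use Weinbaum's theorem [We]: *if $w$ is a cyclically reduced word, then no nonempty proper subword of $w$ is trivial in $\langle x,y\mid w\rangle$.*

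### Step 1. A polyhedron

Write $M$ as a genus two handlebody $H$ with a 2-handle attached along a curve $\beta$. Choose discs $U_1,U_2$ cutting $H$ into a ball, so that $\alpha=\partial U_1\cup\partial U_2$ meets $\beta$ in the least possible number $n$ of points.

No arc of $\beta\setminus\alpha$ returns to the same side of the same disc, since surgery along such an arc would reduce $n$. So $G=\langle x,y\mid w\rangle$, where the word $w$ read along $\beta$ is cyclically reduced of length $n$.

Every region of $\partial H\setminus(\alpha\cup\beta)$ is a disc. Otherwise $H$ has an essential disc missing $\beta$, and hence a nonseparating one. But a knot manifold contains no nonseparating disc. In particular $n\geq2$.

Up to homeomorphism, $M$ is obtained from $H$ by collapsing each circle of an annulus $\beta\times[-1,1]\subset\partial H$ to a point. The annulus becomes the tunnel $h$, with endpoints $A$ and $B$. The torus $\partial M$ acquires a cell structure with vertices $A,B$, each of valence $n$. Its edges are the $n$ arcs of $\alpha$, and its faces are the regions. By minimality no face is a monogon.

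Cutting along $U_1$ and $U_2$ gives a polyhedron $\Pi$. Its faces are four *disc faces*, glued in pairs by $x$ and $y$, and the boundary faces. It has $n$ *tunnel edges*, one for each arc of $\beta\setminus\alpha$. Their $2n$ endpoints are the *corners* of $\Pi$. Each corner lies on one boundary face and on exactly two disc faces. These two are distinct because $w$ is cyclically reduced.

### Step 2. The boundary triangulation

Flatten each boundary bigon to an edge. Bigons cannot form a closed chain on a torus, so this changes the homeomorphism type of neither $M$ nor $\Pi$. Triangulate the other boundary faces by diagonals. The resulting triangulation of $\partial M$ has two vertices and hence four triangles. It has two further properties.

**(a) Every loop edge is essential.** Suppose a loop at $A$, say, bounds a disc. If the disc does not contain $B$, an innermost loop bounds a monogon, which is impossible. If it contains $B$, the same argument shows that there are no loops at $B$. Then all $n$ arcs of $\alpha$ run from $B$ to $A$ inside the disc. This is impossible because they cut the torus into discs.

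**(b) There are two edges from $A$ to $B$ that are not homotopic rel endpoints.** The graph formed by the arcs of $\alpha$ is connected and carries $H_1(\partial M)$. If (b) failed, its loops would generate $H_1(\partial M)$. The two valences are equal, so there would be loops at both vertices. A loop at $A$ is disjoint from a loop at $B$, so by (a) all loops would be parallel. This is a contradiction.

### Step 3. The triangulation of $M$ and its heights

Cone $\Pi$ from an interior point $X$. The cones on the two copies of $U_i$ glue to a bipyramid. Triangulate it as the join of its axis with the polygon $\partial U_i$. This triangulates $M$ with three vertices $A,B,X$. The edges are the boundary edges, the tunnel $h$, the two axes, and one *spoke* from $X$ to each corner of $\Pi$.

Order $G\times\mathbb Q$ lexicographically, using the given left order. This set is order-isomorphic to $\mathbb Q$, so the left action of $G$ extends to $\mathbb R$. It is free on the dense subset $G\times\mathbb Q$, and every open interval meets infinitely many orbits in this subset. We choose the heights of the three vertex orbits in three different such orbits, so $f$ will be injective.

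Give a lift $\widetilde A$ in the boundary plane stabilized by $P$ the height $t_*=(1,0)$, and extend equivariantly. By (b), a lift $\widetilde B$ in that plane is adjacent to two distinct lifts of $A$. Give $\widetilde B$ a height strictly between theirs.

There are now directed boundary edges both from $A$ to $B$ and from $B$ to $A$. So around each boundary vertex, the boundary edges switch at least twice between incoming and outgoing. Each of the four boundary triangles accounts for exactly one switch, at its middle vertex. Therefore:

**(c) At each of $A,B$, the outgoing boundary edges span a single arc of the boundary circle of the link.**

Rename $A,B$ as $Y^-,Y^+$ so that $h$ is directed from $Y^-$ to $Y^+$. Fix a lift $\widetilde\Pi$.

**(d) The polyhedron $\widetilde\Pi$ has a unique lowest corner.** The copies of $\Pi$ around a suitable lift $\widetilde h$ are $w_0\widetilde\Pi,\dots,w_{n-1}\widetilde\Pi$, where $w_i$ is the prefix of $w$ of length $i$. So the tunnel edges of $\widetilde\Pi$ map to the edges $w_i^{-1}\widetilde h$. By Weinbaum's theorem the $w_i$ are distinct in $G$. The lower endpoints of these edges therefore have distinct heights. Every other corner is higher than one of them, which proves (d).

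Call the lowest corner $c$ and its height $t_0$. Let $\gamma_1\widetilde\Pi$ and $\gamma_2\widetilde\Pi$ be the neighbours across the two disc faces at $c$. Each $\gamma_i$ is one of $x^{\pm1},y^{\pm1}$, so it is nontrivial by Weinbaum's theorem. The polyhedron $\gamma_i\widetilde\Pi$ contains the vertex $c$, and its lowest height is $\gamma_it_0\ne t_0$. Hence
$$\gamma_it_0<t_0<\gamma_i^{-1}t_0\qquad(i=1,2).$$
In particular, the two faces at $c$ are not paired with each other. The four neighbours of $\widetilde\Pi$ are thus the polyhedra $\gamma_i^{\pm1}\widetilde\Pi$.

Give the centre of $\widetilde\Pi$ a height $t_1>t_0$. Choose it so close to $t_0$ that it is below every corner except $c$, and so that $\gamma_it_1<t_1<\gamma_i^{-1}t_1$.

### Step 4. Every vertex is regular

The link of $X$ is $\partial\Pi$, with each disc face coned from its centre. Its descending vertices are $c$ and the centres of the two disc faces at $c$. They span a path, so $X$ is regular.

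At $Y^+$, the tunnel and all spokes are incoming. Every triangle not contained in $\partial M$ has a vertex at $X$. So the ascending link is just the arc in (c), and $Y^+$ is regular.

At $Y^-$, let $J$ be the arc in (c). The only other outgoing edges are $h$ and the spoke $e$ at $c$. In the link, $h$ is adjacent only to spokes, and it is joined to $e$ by exactly one edge.

The boundary edges of $\Pi$ at $c$ all lead to higher corners, so they span a subarc $J'\subset J$, possibly a point. The simplices joining $e$ to the boundary circle form the cone on $J'$. The ascending link is therefore the union of $J$, this cone, and one free edge from $e$ to $h$. It collapses onto $J$, so $Y^-$ is regular.

Lemma 5 now gives a co-oriented foliation $\mathcal F$ transverse to $\partial M$.

### Step 5. Tautness and the boundary slope

The directed 1-skeleton of $\partial M$ is strongly connected. So is that of $M$, since there are spokes $Y^-\to X$ and $X\to Y^+$. Every edge thus lies on a directed cycle, and such a cycle is a closed transversal.

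By Lemma 5, every leaf meets a closed transversal, so $\mathcal F$ is taut. Likewise every boundary leaf meets a closed transversal in $\partial M$, so there is no Reeb annulus.

Represent the slope by a primitive element $r\in P$, and complete it to a basis $r,s$ with $s>1$. Then $s^ir^j>1$ for all $i\ge1$ and all $j$. Consequently $T=\sup_j r^jt_*$ is finite and fixed by $r$.

The vertex $s^ir^j\widetilde A$ lies above $T$ for $i\ge2$ and below $T$ for $i\le-1$. Each lift of $B$ has height between those of two adjacent lifts of $A$. So in the quotient of the boundary plane by $\langle r\rangle$, the level set $\{f=T\}$ is a compact 1-manifold separating the two ends. It contains an essential circle, which projects to a closed leaf of slope $r$. This proves Theorem 1. ∎

### Proof of Corollary 2

By [BGH1, Theorem 1.3(2)], every slope whose distance from $\lambda$ divides $2g-1$ is the slope of a left order. Apply Theorem 1.

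For (2), the complement of $M$ is a knot manifold whose longitude is glued to a slope at distance one from $\lambda$. That longitude is CTF-detected by Gabai's theorem [Ga1]. A union of two knot manifolds that matches CTF-detected slopes has a co-oriented taut foliation [BGH1, Theorem 5.2]. ∎

## 4. Proof of Theorem 4

### 4.1. A cohomology class

Let $M$ be the exterior of $K$, with the pseudo-Anosov suspension flow on its interior. Let $M^\circ$ be this interior minus the singular orbits. Suppose the $i$-th singular orbit has $p_i\ge3$ prongs and period $n_i$. Let $m_i$ be its meridian, oriented by the fibre.

The group $H_1(M^\circ)$ is free on $\mu$ and the $m_i$, and $\lambda=\sum n_im_i$. Define $\omega\in H^1(M^\circ;\mathbb Z)$ by
$$\omega(\mu)=v,\qquad \omega(m_i)=p_i-2.$$
The Euler–Poincaré formula $\sum n_i(p_i-2)+(N-2)=4g-4$ gives $\omega(\lambda)=u$.

A peripheral loop reverses the co-orientation of the stable foliation exactly when it crosses an odd number of prongs. Since $v\equiv k\pmod 2$, the class $\omega$ reduces mod 2 to the obstruction to co-orientability.

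Let $E\to M^\circ$ be the principal $\mathbb Z$-bundle defined by $\omega$, and identify $E/2\mathbb Z$ with the co-orientation cover. Each fibre of $E$ is ordered. Each element $e$ *points* to one side of the stable leaf, and $e+1$ points to the other.

Put $r=p\mu+q\lambda$ and $\Delta=|qN-pk|$. The hypotheses say
$$|\omega(r)|<\Delta,\qquad\omega(\delta)\neq0.$$
Since $\omega(r)\equiv\Delta\pmod2$, we have $\Delta\ge2$.

By [Fr], the flow extends to a pseudo-Anosov flow on $W=S^3_{p/q}(K)$ in which the core has $\Delta$ prongs. The orbit space $\mathcal O$ of the lifted flow on $\widetilde W$ is a plane, and $W$ is irreducible [FM]. Put $\Gamma=\pi_1W$. By [BRW, Theorem 1.1], it suffices to find a nontrivial order-preserving action of $\Gamma$ on a linearly ordered set.

**The case $\Delta=2$.** Here $\omega(r)=0$. The action of $\Gamma$ on $\mathcal O$ extends to a closed disc, and is nontrivial on its boundary circle [Fe]. The associated disc bundle over $W$ has a tautological section, which identifies its boundary with the circle bundle normal to the flow.

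Represent $\omega$ by a map $\theta:M^\circ\to\mathbb R/\mathbb Z$. Rotate the stable line field, within the fibres, through the angle $\pi\theta$. By the parity of $\omega$, this gives a well-defined direction field. Its index at the $i$-th singular orbit is $(1-p_i/2)+\omega(m_i)/2=0$. Its index at the core is also zero.

So the circle bundle has a section, and the circle action has zero Euler class. It lifts to a nontrivial action on $\mathbb R$, as required.

From now on assume $\Delta\ge3$.

### 4.2. Chains in the orbit space

Sections 4.2 and 4.3 also apply to the *unfilled case*, which we need in Section 5. There $\Gamma=G$, and $\mathcal O$ is the metric completion of the universal cover of the punctured fibre with its singular flat metric.

The *marked points* of $\mathcal O$ are its singular points, including the lifts of the core or the completion points. Each has at least three prongs, possibly infinitely many. The bundle $E$ gives a $\Gamma$-equivariant bundle on the complement of the marked points.

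"Leaf" means stable leaf, and a *side* of a leaf is a component of its complement. We use the standard facts that a leaf contains at most one marked point, that a regular leaf has two sides, and that a singular leaf has one side for each pair of consecutive prongs. Also, a stable and an unstable leaf meet at most once.

An *arc* is a compact unstable segment with no marked point in its interior. A *chain* from a leaf $L$ to a leaf $L'$ is a sequence of arcs $\sigma_1,\dots,\sigma_m$ starting on $L$ and ending on $L'$, such that:

- the end of $\sigma_i$ and the start of $\sigma_{i+1}$ lie on a common leaf $L_i$;
- the arcs $\sigma_i$ and $\sigma_{i+1}$ lie on different sides of $L_i$.

A chain meets precisely $L$, $L'$ and the leaves separating them, in their natural order. Call this set of leaves $[L,L']$.

**Lemma 6.** *Any two distinct leaves are joined by a chain. For three distinct leaves, the sets $[L,L']$, $[L',L'']$ and $[L,L'']$ have a common member.*

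*Proof.* Two arcs leaving a leaf on the same side initially cross the same leaves. As long as they do so, the strip between them has no marked point in its interior, because marked points have at least three prongs.

This strip lifts to a Euclidean rectangle in the universal cover of the punctured fibre. Its closure in the metric completion is a compact rectangle, so there is a last leaf meeting both arcs. At this leaf, either one of the arcs ends or they continue on different sides.

Since $\mathcal O$ is connected, there is a sequence of arcs from $L$ to $L'$ satisfying the first condition for a chain. Take one with the fewest arcs. Wherever the second condition fails, shorten the two arcs as above. By minimality no arc disappears, so the result is a chain.

For the second statement, suppose $L''\notin[L,L']$. Call a leaf of $[L,L']$ *forward* if $L''$ and $L'$ lie on the same side of it, and *backward* if $L''$ and $L$ do. These conditions are mutually exclusive. They are open along the chain, by the first sentence of the proof. Since $L$ is not backward and $L'$ is not forward, some leaf is neither. That leaf belongs to all three sets. ∎

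### 4.3. From local orders to a global order

For a side $C$ of a leaf $L$, the bundle $E$ is trivial on a thin collar of $L$ in $C$. Its sections there form an ordered copy of $\mathbb Z$. They point alternately *outward*, into $C$, and *inward*, toward $L$. We identify each inward section with the gap between its two outward neighbours.

Let $D_L$ be the set of outward sections over all sides of $L$. If $L$ is regular, then $D_L$ is the fibre of $E$ along $L$, with its usual order.

Suppose $L$ is singular. Trivialize $E$ on the universal cover of a punctured neighbourhood of its marked point, and number the sides there by $j\in\mathbb Z$. The outward sections are then
$$\widetilde D=\{(j,e)\in\mathbb Z^2: j\equiv e \bmod 2\}.$$
An element $\gamma$ of the corresponding peripheral group of $M^\circ$ translates $\widetilde D$ by $(\iota(\gamma),\omega(\gamma))$, where $\iota(\gamma)$ is the signed number of prongs crossed. The set $D_L$ is the quotient of $\widetilde D$ by the meridian, which is $m_i$ or $r$. At a completion point, $D_L=\widetilde D$.

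Call a linear order on $D_L$ *admissible* if
$$(j,e)<(j\pm1,e+1)\quad\text{for all }(j,e).$$
Such an order extends the given order on each side. The elements belonging to any one side are unbounded above and below.

**Proposition 7.** *Suppose that for each singular leaf $L$, the set $D_L$ has an admissible order invariant under the stabilizer of $L$. Then $\Gamma$ acts nontrivially on a linearly ordered set $\Omega$. Moreover, for each singular leaf $L$ there is a nondecreasing surjection $\Omega\to D_L$, written $a\mapsto a[L]$, and these maps are equivariant.*

*Proof.* Choose the orders equivariantly. For a regular leaf $L$, let $\Omega_L=D_L+\frac12$ be the set of gaps of $D_L$. The union $D_L\cup\Omega_L$ is ordered like $\frac12\mathbb Z$. Let $\Omega$ be the disjoint union of the $\Omega_L$. The group acts nontrivially on $\Omega$ because it moves regular leaves.

*Transport.* For $a\in\Omega_L$ put $a[L]=a$. For another leaf $L'$, define $a[L']\in D_{L'}$ by following a chain from $L$ to $L'$.

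Start with whichever of $a\pm\frac12$ points backward along $\sigma_1$, and continue it as a section of $E$ over the interior of $\sigma_1$. At $L_1$ it gives an element of $D_{L_1}$. This element lies in a unique gap between the outward sections on the side containing $\sigma_2$. That gap is an inward section, so it points backward along $\sigma_2$. Continue in this way until reaching $L'$.

Subdividing an arc does not change the result. This is immediate at a regular leaf. At a prong it follows from the inequalities $(j\pm1,e-1)<(j,e)<(j\pm1,e+1)$.

After subdivision, any two chains consist of corresponding arcs that cross the same leaves. Corresponding arcs bound a strip with no marked point in its interior. Hence $a[L']$ is independent of the chain, and the construction is equivariant.

*Comparison.* Let $a\in\Omega_L$ and $b\in\Omega_{L'}$, with $L\ne L'$. For $Q\in[L,L']$ the elements $a[Q]$ and $b[Q]$ are distinct. We claim that their order does not depend on $Q$.

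Over each arc of a chain, $a$ and $b$ give sections pointing in opposite directions. These sections keep their order along the arc.

At a junction $Q$, the element $b[Q]$ is an outward section on the outgoing side. We have $a[Q]<b[Q]$ exactly when the gap containing $a[Q]$ is below $b[Q]$. So the order at $Q$ agrees with the order over the outgoing arc. By symmetry it also agrees with the order over the incoming arc.

At the endpoint $L$, replacing $a$ by the chosen neighbour $a\pm\frac12$ does not change its order relative to $b[L]$, which has the opposite parity to that neighbour. The same holds at $L'$. This proves the claim.

Define $a<b$ if $a[Q]<b[Q]$ for $Q\in[L,L']$, and use the given order within each $\Omega_L$.

*Transitivity.* Take three distinct elements $a,b,c$. If their leaves are distinct, let $Q$ be the common leaf from Lemma 6. Otherwise let $Q$ be a leaf carrying at least two of them. In both cases $a,b,c$ compare exactly as $a[Q],b[Q],c[Q]$ do. These lie in a linearly ordered set, so the relation is transitive.

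Finally, let $L$ be singular. Regular leaves crossing short arcs from $L$ show that $a\mapsto a[L]$ is onto. Suppose $a[L]<b[L]$. If $a$ and $b$ lie on different sides of $L$, then $a<b$ by definition. Otherwise admissibility gives $c$ on an adjacent side with $a[L]<c[L]<b[L]$, and so $a<c<b$. Thus the map is nondecreasing. ∎

### 4.4. Choosing the local orders

Return to the filled manifold $W$. Let $L$ be a singular leaf with meridian $m$, and put $t=\omega(m)/\iota(m)$. Then $|t|<1$, by construction if $m=m_i$ and by hypothesis if $m=r$. The function
$$\eta(j,e)=e-tj$$
descends to $D_L$, and it increases strictly from $(j,e)$ to $(j\pm1,e+1)$. So any linear order refining $\eta$ is admissible. The stabilizer of $L$ is infinite cyclic and changes $\eta$ by additive constants.

If $m=m_i$, then $\eta$ is injective on $D_L$. Indeed, a real multiple of $(\pm p_i,p_i-2)$ lies in $\widetilde D$ only if it is an integer multiple. So $\eta$ itself defines an invariant order.

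If $m=r$, then $\delta$ changes $\eta$ by $\omega(\delta)\ne0$, since $\iota(\delta)=0$. Hence the stabilizer acts freely on the set of levels of $\eta$. Order one level in each orbit arbitrarily and extend equivariantly.

Proposition 7 now applies, and Theorem 4 follows. ∎

## 5. Proof of Theorem 3

We use the following known facts.

- $S^3_r(K)$ is an L-space exactly when $r\ge2g-1$ [OS2].
- An L-space has no co-oriented taut foliation [OS1, Bo, KR].
- A CTF-detected slope lies in the closure of the non-L-space filling slopes [BGH1]. So no slope in $(2g-1,\infty)$ is CTF-detected.
- $K$ is fibred [Gh, Ni], with positive fractional Dehn twist coefficient [He, HKM]. By [Ga3, Theorem 8.8], its degeneracy locus is therefore $\delta=d\mu+\lambda$ for some $d>0$.

We also need the following consequence of Li's theorem:

$$\pi_1S^3_r(K)\text{ is left-orderable}\ \Longrightarrow\ S^3_r(K)\text{ has a co-oriented taut foliation.} \tag{2}$$

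For $r=0$ the foliation exists by [Ga2]. Otherwise the surgery is a rational homology sphere of Heegaard genus at most two, with nontrivial torsion-free group. By Haken's lemma it is irreducible of genus two, so [Li] applies.

Take $v=-1$ in Theorem 4, so that $N=d$, $k=1$ and $u=4g-2-d$. For $r=p/q$ we have
$$(qN-pk)^2-(pv+qu)^2=4q^2\,(d-2g+1)(2g-1-r),$$
and $Nv+ku=-2(d-2g+1)$. Therefore
$$(d-2g+1)(2g-1-r)>0\ \Longrightarrow\ \pi_1S^3_r(K)\text{ is left-orderable.} \tag{3}$$

**Lemma 8.** $d\ge2g$.

*Proof.* If $d<2g-1$, then (3) and (2) give a co-oriented taut foliation on the L-space $S^3_{2g}(K)$. This is impossible.

Suppose $d=2g-1$, and use the unfilled case of Section 4. Now $\omega(\delta)=\iota(\delta)=0$ and $|\omega(\mu)|=|\iota(\mu)|=1$. So on $P$ we have $\omega=t\iota$ with $t=\pm1$.

Let $L$ be the leaf through the completion point whose stabilizer is $P$. Order $D_L=\widetilde D$ lexicographically by $(\eta,e)$, where $\eta=e-tj$. This order is admissible and $P$-invariant, and $P$ preserves $\eta$. At the singular orbits use the orders of Section 4.4.

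Proposition 7 gives an ordered $G$-set $\Omega$ with a $P$-invariant initial segment
$$I=\{a\in\Omega:\eta(a[L])\le0\}.$$
The level $\eta=0$ consists of the elements $(j,tj)$, ordered by $tj$. Hence, for any given side of $L$, all sufficiently large elements of $I$ lie on other sides.

Suppose $\gamma\notin P$ preserves $I$. Then the same statement holds for the leaf $\gamma L\ne L$. So some element of $I$ lies both on a side of $L$ missing $\gamma L$ and on a side of $\gamma L$ missing $L$. Such sides are disjoint, a contradiction. Thus the stabilizer of $I$ is exactly $P$.

The translates of $I$ are linearly ordered by inclusion. So every left order on $P$ extends to $G$: declare $\gamma\notin P$ positive when $\gamma I\supsetneq I$. Every rational slope is then the slope of a left order. By Theorem 1 the slope $2g$ is CTF-detected, a contradiction. ∎

By Lemma 8 and (3), the group $\pi_1S^3_r(K)$ is left-orderable for every $r<2g-1$. Together with (2) and the first two facts above, this proves part 2 of Theorem 3.

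For part 1, let $r<2g-1$. The image of $P$ in $\pi_1S^3_r(K)$ is nontrivial, since $P$ normally generates $G$. It is therefore infinite cyclic. The kernel of $G\to\pi_1S^3_r(K)$ is left-orderable because $G$ is [BRW]. The resulting lexicographic order on $G$ has slope $r$, so $r$ is CTF-detected by Theorem 1.

The meridian and $2g-1$ are detected by Corollary 2, and the remaining slopes were excluded above. ∎
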